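\documentclass[]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{proof}{{\medbreak\noindent\it Proof.}\,}{\hfill$\square$\medbreak}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Arc-disjoint $k$-strong and $k$-connected spanning subdigraphs in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A digraph is {\bf $k$-strong} if it has more than $k$ vertices and stays strongly connected whenever fewer than $k$ vertices are deleted. Kriesell conjectured that every graph of sufficiently high connectivity has a spanning tree such that deleting its edges leaves a $k$-connected graph. Garamv\"olgyi, Jord\'an, Kir\'aly and Vill\'anyi proved this with a bound quadratic in $k$, using rigidity theory. For digraphs, results on arc-disjoint spanning subdigraphs have mostly been confined to special classes, such as semicomplete compositions.

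We prove a theorem of this kind for all digraphs. The arc set of every $90k$-strong digraph can be partitioned into a $k$-strong spanning subdigraph and a spanning subdigraph which has minimum semi-degree at least $k$ and a $k$-connected underlying graph. In particular, the directed version of Kriesell's conjecture holds with a linear bound. The bound is best possible up to the constant factor. The proof maximizes a weighted connectivity and bounds the rank of the cuts that are tight at a maximum.
\end{abstract}

\noindent{\bf Keywords:} \texttt{arc-disjoint subdigraphs; vertex-connectivity; non-separating spanning tree; strong arc decomposition; Kriesell's conjecture; uncrossing}

\section{Introduction}\label{intro}

For terms not defined here or in Section \ref{sec:term}, see \cite{book}. Digraphs are finite and have no loops or parallel arcs, but they may have 2-cycles. A digraph is {\bf $k$-strong} if it has at least $k+1$ vertices and deleting any set of fewer than $k$ vertices leaves a strong digraph. It is {\bf $k$-arc-strong} if deleting any set of fewer than $k$ arcs leaves a strong digraph. The {\bf underlying graph} $UG(D)$ is the simple graph in which two vertices are adjacent when $D$ has an arc between them. The {\bf minimum semi-degree} is the smallest of all in-degrees and out-degrees.

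The basic packing theorem for digraphs is due to Edmonds.

\begin{thm}\cite{edmonds}\label{edmonds}
A digraph has $k$ arc-disjoint out-branchings rooted at $s$ if and only if at least $k$ arcs enter every non-empty set of vertices not containing $s$.
\end{thm}

Much less is understood when the subdigraphs to be packed must also lead back to the root. It is NP-complete to decide whether a digraph has a {\bf good pair}, that is, an out-branching and an in-branching with no common arc (see \cite{bang91}). Bang-Jensen and Wang \cite{bangwang} classified the semicomplete compositions and the quasi-transitive digraphs that have a good pair with prescribed roots. For general digraphs, Thomassen \cite{thomassen} conjectured that large arc-connectivity forces a good pair, and Bang-Jensen and Yeo proposed the following stronger statement.

\begin{conj}\cite{bangyeo04}\label{conj:BY}
There is an integer $K$ such that every $K$-arc-strong digraph has two arc-disjoint strong spanning subdigraphs.
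\end{conj}

Published results on these two conjectures concern restricted classes, for example semicomplete digraphs \cite{bangyeo04}, semicomplete compositions \cite{BGY} and digraphs of independence number two \cite{BBHY}.

Bang-Jensen and Kriesell \cite{bangkriesell} considered the mixed problem in which one subdigraph must be strong and the other need only be connected in the undirected sense. Equivalently, one asks for a {\bf non-separating spanning tree}, a spanning tree such that deleting its arcs leaves a strong digraph. This problem is also NP-complete \cite{bangyeo12}. Bang-Jensen, Bessy and Yeo \cite{BBY} gave sufficient conditions for digraphs of independence number two.

If the remainder has to be highly vertex-connected, the question is difficult even for undirected graphs. Kriesell conjectured (see \cite[Problem 444]{problems}) that for every $k$, each graph of large enough connectivity has a spanning tree $T$ such that deleting $E(T)$ leaves a $k$-connected graph. Jord\'an \cite{jordan} settled the case $k=2$. The conjecture was proved in full by Garamv\"olgyi, Jord\'an, Kir\'aly and Vill\'anyi.

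\begin{thm}\cite{GJKV}\label{GJKV}
Every $(k^2+3k+5)$-connected graph has a spanning tree such that deleting its edges leaves a $k$-connected graph. Every $10tk(k+1)$-connected graph has $t$ edge-disjoint $k$-connected spanning subgraphs.
\end{thm}

The proof packs rigid spanning subgraphs; see Bai, Bang-Jensen and Yan \cite{BBYan} for sharp thresholds for such packings. Rigidity is a property of the undirected graph and gives no control over the directions of the arcs. We know of no published result which guarantees, for general digraphs of any fixed connectivity, a spanning tree whose deletion leaves a 2-strong digraph.

Our main theorem gives such a guarantee for every $k$, and it allows a $k$-connected subgraph in place of the tree. For a set $E'$ of edges of $UG(D)$, let $D(E')$ be the spanning subdigraph of $D$ formed by all arcs whose ends are joined by an edge of $E'$.

\begin{thm}\label{main}
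Let $k\geq 1$ and let $D$ be a $90k$-strong digraph with $UG(D)=(V,E)$. Then $E$ has a partition $E_1,E_2$ such that
\begin{itemize}
\item[(i)] $D(E_1)$ is $k$-strong;
\item[(ii)] the graph $(V,E_2)$ is $k$-connected and $D(E_2)$ has minimum semi-degree at least $k$.
\end{itemize}
\end{thm}

The factor $90$ cannot be replaced by any number smaller than $2$, since every vertex needs $k$ in-arcs in each part. Because the two arcs of a 2-cycle are kept together, the theorem applies to undirected graphs through their complete biorientations. In that special case it replaces the quadratic bound for two subgraphs in Theorem \ref{GJKV} by a linear one. For general digraphs it gives the directed version of Kriesell's conjecture.

\begin{coro}\label{kriesell}
Every $90k$-strong digraph has a spanning tree such that deleting its arcs leaves a $k$-strong digraph.
\end{coro}

Theorem \ref{main} does not assert that $D(E_2)$ is strong, so we do not prove Conjecture \ref{conj:BY}. We prove the version in which one of the two parts is undirected, and we do so for vertex-connectivity of every order.

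The proof gives each edge two weights with a fixed small product, one for each part, and maximizes the smaller of the two weighted connectivities. If the maximum is too small, we find a direction which leaves every tight cut unchanged to first order, and strict convexity yields an improvement. Several ingredients are adapted from earlier work. Uncrossing pairs of sets is due to Frank and Jord\'an \cite{frankjordan}. Bounding the rank of an uncrossed family by distributing credits follows Jain \cite{jain}. Moving inside the kernel of the tight constraints goes back to Beck and Fiala \cite{beckfiala}, and the use of convexity along the move resembles pipage rounding \cite{ageev}. Excluding cuts with a small side in order to make uncrossing effective is in the spirit of Cheriyan and V\'egh \cite{cheriyanvegh}.

{\bf Outline of the paper:} Section \ref{sec:term} fixes the terminology. In Section \ref{sec:weighted} we state a rank inequality, Theorem \ref{rank}, and derive Theorem \ref{main} from it. Section \ref{sec:tight} describes the tight cuts of a single weighted digraph, and Section \ref{sec:proof} uses this description to prove the rank inequality. Section \ref{sec:cons} contains consequences and Section \ref{sec:remarks} contains open problems.

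\section{Terminology and additional results}\label{sec:term}

An arc {\bf lies over} the edge of the underlying graph that joins its ends. The {\bf complete biorientation} of a graph is obtained by replacing each edge by a 2-cycle.

A {\bf cut} on a set $V$ is an ordered pair $B=(X,Y)$ of disjoint non-empty subsets of $V$. We call $X$ the {\bf tail}, $Y$ the {\bf head}, and both of them the {\bf sides} of $B$. The {\bf separator} of $B$ is $S(B)=V\setminus(X\cup Y)$, and the {\bf reverse} of $B$ is $(Y,X)$. For a cut named $B_i$ we write $X_i,Y_i,S_i$ for its tail, head and separator. In a digraph $H$ on $V$, the set of arcs from $X$ to $Y$ is denoted by $\delta_H(B)$. If $|V|>k$, then $H$ is $k$-strong if and only if $\delta_H(B)\neq\emptyset$ for every cut $B$ with $|S(B)|<k$.

We write $B_1\leq B_2$ if $Y_1\subseteq Y_2$ and $X_1\supseteq X_2$. A {\bf chain} is a set of pairwise comparable cuts. The {\bf interior} of a chain $B_0<\dots<B_m$ is the set $X_0\cap Y_m$.

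Two cuts are {\bf dependent} if their heads intersect and their tails intersect. They {\bf cross} if they are dependent and incomparable. A family of cuts is {\bf cross-free} if no two members cross. Two cuts cross if and only if their reverses do. For dependent cuts $B_1,B_2$ we define the cuts
\[
B_1\wedge B_2=(X_1\cup X_2,\;Y_1\cap Y_2),\qquad B_1\vee B_2=(X_1\cap X_2,\;Y_1\cup Y_2).
\]

Two partitions of a set into two non-empty parts are {\bf compatible} if a part of one is disjoint from a part of the other.

\begin{lem}\label{bipart}
Let $\mathcal P$ be a family of pairwise compatible partitions of an $N$-element set into two non-empty parts, where $N\geq2$. Then $|\mathcal P|\leq 2N-3$. If every two elements are separated by a member of $\mathcal P$, then some member has a part of size one.
\end{lem}

\begin{proof}
Fix an element $x$. The parts not containing $x$ form a laminar family of non-empty subsets of an $(N-1)$-element set, so there are at most $2N-3$ of them. For the second claim take an inclusion-wise minimal part $P$. If $|P|\geq 2$, some member separates two elements of $P$. By compatibility, one of its parts is then a proper subset of $P$, a contradiction.
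\end{proof}

\section{Formulating the weighted problem}\label{sec:weighted}

From here until the end of Section \ref{sec:proof}, $D$ is a $90k$-strong digraph with $UG(D)=(V,E)$, and
\[
\kappa=k-1,\qquad \Gamma=4\kappa+1 .
\]
Let $H_1=D$ and let $H_2$ be the complete biorientation of $UG(D)$. Suppose that $c_1,c_2$ are positive weight functions on $E$. For $i\in\{1,2\}$ there are two kinds of {\bf constraints of colour $i$}. Each constraint has a set of edges and a value.
\begin{itemize}
\item Every cut $B$ is a constraint. Its edge set $E'$ consists of the edges over which the arcs of $\delta_{H_i}(B)$ lie. Its value is $|S(B)|+c_i(E')$.
\item For every $v\in V$ and $T\subseteq V-v$ there is an {\bf in-star} with {\bf centre} $v$. Its edge set $E'$ consists of the edges over which the arcs $uv$ of $D$ with $u\notin T$ lie. Its value is $|T|+c_i(E')-\Gamma$. {\bf Out-stars} are defined in the same way, using the arcs $vu$.
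\end{itemize}
Let $\Phi$ be the smallest value of any constraint of either colour. A constraint is {\bf tight} if its value is $\Phi$. Let $F$ be the set of edges that belong to at least one tight constraint. Let $W_i\subseteq\mathbb R^F$ be the space spanned by the incidence vectors of the edge sets of the tight constraints of colour $i$.

\begin{thm}\label{rank}
If $\Phi<k$, then $\dim W_1+\dim W_2<|F|$.
\end{thm}

We first show that this implies the main theorem.

\medbreak\noindent{\it Proof of Theorem \ref{main}.}
Put $\varepsilon=1/(|E|+1)$ and define $M>0$ by $\varepsilon\exp(M)=5k$. To each $t\in[-M,M]^E$ we associate the weights
\[
c_1(e)=\varepsilon\exp(t_e),\qquad c_2(e)=\varepsilon\exp(-t_e).
\]
There are finitely many constraints, so $\Phi$ is a continuous function of $t$. Choose $t$ so that $\Phi$ is maximum and, subject to this, the number of tight constraints is minimum. This choice implies the following.
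\begin{itemize}
\item[$(*)$] There are no points $t'\in[-M,M]^E$ arbitrarily close to $t$ at which no tight constraint has a smaller value than at $t$ and some tight constraint has a larger value.
\end{itemize}
Indeed, near $t$ the non-tight constraints keep a value above $\Phi$. So such a point $t'$ would have a larger minimum value, or the same minimum value and fewer tight constraints.

We claim that $\Phi\geq k$. Suppose not. An edge $e$ of a tight constraint of colour $i$ satisfies $c_i(e)<k+\Gamma<5k$, so $t_e$ can be moved in the direction that increases $c_i(e)$. By $(*)$, the edge $e$ must also belong to a tight constraint of the other colour. Therefore $|t_e|<M$ for every $e\in F$.

By Theorem \ref{rank} there is a non-zero vector $z\in\mathbb R^F$ such that $\sum_{e\in E'}c_i(e)z_e=0$ for the edge set $E'$ of every tight constraint of colour $i$, for $i=1,2$. Extend $z$ by zeros outside $F$. For small $s>0$ the point $t+sz$ lies in $[-M,M]^E$. When we move to it, the value of a tight constraint of colour $1$ changes by
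\[
\sum_{e\in E'}c_1(e)\bigl(\exp(sz_e)-1\bigr)=\sum_{e\in E'}c_1(e)\bigl(\exp(sz_e)-1-sz_e\bigr).
\]
This is non-negative, and it is positive if $z$ does not vanish on $E'$. The same holds in colour $2$, with $-z$ in place of $z$. Since $z\neq 0$ and every edge of $F$ is in a tight constraint, this contradicts $(*)$. Hence $\Phi\geq k$.

Let $E_1=\{e:t_e>0\}$ and $E_2=E\setminus E_1$. Every edge outside $E_i$ has $c_i(e)\leq\varepsilon$, so $c_i(E\setminus E_i)<1$. Thus every cut of colour $i$ whose separator has fewer than $k$ vertices contains an edge of $E_i$, as otherwise its value would be less than $k$. This shows that $D(E_1)$ is $k$-strong and $(V,E_2)$ is $k$-connected. Finally, suppose that the set $T$ of in-neighbours of a vertex $v$ in $D(E_2)$ has fewer than $k$ elements. Then the in-star of colour $2$ given by $v$ and $T$ has value less than $k$, which is impossible. Out-neighbours are treated in the same way. \hfill$\square$\medbreak

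\section{Tight cuts in one weighted digraph}\label{sec:tight}

Assume that $\Phi<k$, and fix a colour $i$. In this section we write $H=H_i$, $c=c_i$ and $\delta=\delta_H$, and all tight cuts are of colour $i$. The weight of an arc is the weight of the edge over which it lies. For a cut $B$, let $\chi(B)\in\mathbb R^E$ be the incidence vector of its edge set. For $v\in V$, let $d(v)$ be the number of edges of $F$ incident with $v$.

Every cut satisfies
\begin{equation}\label{eq:cut}
|S(B)|+c(\delta(B))\geq\Phi .
\end{equation}
A tight cut has $|S(B)|\leq\kappa$, and all its arcs lie over edges of $F$. Since $D$ is a subdigraph of $H$, the star constraints give
\begin{equation}\label{eq:star}
|T|+c\bigl(\{uv\in A(H):u\notin T\}\bigr)\geq\Phi+\Gamma\qquad\text{for all } v\in V,\ T\subseteq V-v,
\end{equation}
together with the same inequality for the arcs leaving $v$. These properties are preserved when all arcs and all cuts are reversed. Hence whatever we prove for heads also holds for tails.

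\begin{lem}\label{large}
Let $Q$ be a non-empty intersection of the heads of $m$ tight cuts, or of their tails. Then $|Q|\geq4\kappa+2$ if $m=1$, $|Q|>3\kappa$ if $m=2$, and $|Q|>2\kappa$ if $m=3$.
\end{lem}

\begin{proof}
Let $v\in Q=Y_1\cap\dots\cap Y_m$ and put $T=(Q-v)\cup S_1\cup\dots\cup S_m$. An arc $uv$ with $u\notin T$ has its tail in some $X_j$, so it belongs to $\delta(B_j)$. By (\ref{eq:star}), $\Phi+\Gamma\leq |Q|-1+m\Phi$. Thus $|Q|\geq4\kappa+2-(m-1)\Phi$, and the bounds follow from $\Phi<\kappa+1$.
\end{proof}

Call a cross-free family $\cL$ of tight cuts {\bf saturated} if every tight cut outside $\cL$ crosses a member of $\cL$. The next lemma is the standard uncrossing argument.

\begin{lem}\label{span}
If $\cL$ is saturated, then $\{\chi(B):B\in\cL\}$ spans $\chi(B')$ for every tight cut $B'$.
\end{lem}

\begin{proof}
Let $B_1,B_2$ be dependent tight cuts. The separators of $B_1\wedge B_2$ and $B_1\vee B_2$ have total size $|S_1|+|S_2|$, and
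\[
\chi(B_1\wedge B_2)+\chi(B_1\vee B_2)\leq\chi(B_1)+\chi(B_2).
\]
As all weights are positive, (\ref{eq:cut}) forces equality here and shows that $B_1\wedge B_2$ and $B_1\vee B_2$ are tight.

Suppose the lemma fails. Among the tight cuts whose vector is not spanned, let $B_1$ cross as few members of $\cL$ as possible. It crosses some $B_2\in\cL$. By the equality above and by symmetry, we may assume that the vector of $C=B_1\wedge B_2$ is not spanned. Since $C\leq B_2$, the cut $C$ does not cross $B_2$. So we reach a contradiction once we show that every $B_3\in\cL$ crossing $C$ also crosses $B_1$.

The head $Y_3$ meets $Y_1\cap Y_2$. Neither $B_3\geq B_1$ nor $B_3\geq B_2$ holds, since either would give $B_3\geq C$. As $B_3$ does not cross $B_2$, we have $B_3\leq B_2$ or $X_3\cap X_2=\emptyset$.

If $B_3\leq B_2$, then $X_3\supseteq X_2$ meets $X_1$, and $B_3\leq B_1$ is impossible because it would give $B_3\leq C$. If $X_3\cap X_2=\emptyset$, then $X_3$ meets $X_1$ because it meets $X_1\cup X_2$, and $B_3\leq B_1$ is impossible because $X_1$ meets $X_2$. In both cases $B_3$ crosses $B_1$.
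\end{proof}

\subsection{The rank of a chain}

\begin{lem}\label{chain}
Let $B_0<\dots<B_m$ be a chain of tight cuts with interior $I$. The space spanned by $\chi(B_0),\dots,\chi(B_m)$ has dimension at most
\[
2\kappa+1+\sum_{v\in I}\min\{d(v)/2,\,2\}.
\]
\end{lem}

\begin{proof}
Consider {\bf step} $j$, from $B_{j-1}$ to $B_j$. For $v\in Y_j\setminus Y_{j-1}$, the {\bf in-bundle} of $v$ is the set of arcs from $X_j$ to $v$. For $u\in X_{j-1}\setminus X_j$, the {\bf out-bundle} of $u$ is the set of arcs from $u$ to $Y_{j-1}$. The set $\delta(B_j)$ is obtained from $\delta(B_{j-1})$ by adding the in-bundles and deleting the out-bundles of step $j$. Over all steps, each vertex owns at most one bundle of each kind.

Every bundle has weight at most $1$. For the in-bundle of $v$, apply (\ref{eq:cut}) to $(X_j,Y_j-v)$, which is a cut because $|Y_j|\geq2$ by Lemma \ref{large}. Out-bundles are symmetric. Call an arc of weight exactly $1$ a {\bf unit arc}. A bundle containing a unit arc contains no other arc, and all other arcs in bundles have weight strictly between $0$ and $1$.

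Call a step {\bf active} if one of its bundles contains a non-unit arc. In step $j$, the weight added minus the weight deleted is the integer $|S_{j-1}|-|S_j|$. So the bundles of an active step contain at least two non-unit arcs.

The vectors of the chain are spanned by $\chi(B_0)$, one coordinate vector for each unit arc that occurs in a bundle, and one vector for each active step. To count these, give each bundle $b$ a credit of $\min\{|b|,2\}/2$. Give a further credit of $1/2$ to each unit arc of $\delta(B_0)$, and another $1/2$ to each unit arc of $\delta(B_m)$.

Each active step collects at least $1$ from its bundles of non-unit arcs. A unit arc that occurs in a bundle belongs to $\delta(B_0)$ or to an in-bundle, and it also belongs to $\delta(B_m)$ or to an out-bundle. So it collects at least $1$ as well. Hence the dimension is at most $1$ plus the total credit.

Since $\Phi<\kappa+1$, there are at most $\kappa-|S_0|$ unit arcs in $\delta(B_0)$ and at most $\kappa-|S_m|$ in $\delta(B_m)$. The owner of an in-bundle lies in $I\cup S_0$, and the owner of an out-bundle lies in $I\cup S_m$. So all credits other than those of bundles owned by vertices of $I$ add up to at most
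\[
\frac{\kappa-|S_0|}{2}+\frac{\kappa-|S_m|}{2}+|S_0|+|S_m|\leq2\kappa .
\]

Finally, let $v\in I$ own an in-bundle in step $j$ and an out-bundle in step $h$. As $v\in X_{h-1}\cap Y_j$, we have $h-1<j$, so $Y_{h-1}$ is disjoint from $X_j$. The arcs of the two bundles therefore lie over distinct edges of $F$ at $v$, and their credits sum to at most $\min\{d(v)/2,2\}$.
\end{proof}

\subsection{Regions and blocks}

Fix a cross-free family $\cL$ of tight cuts. A {\bf region} is a non-empty set $P\cap P'$, where $P$ and $P'$ are both heads or both tails of members of $\cL$. We allow $P=P'$, so every side of a member of $\cL$ is a region. By Lemma \ref{large}, a region has more than $3\kappa$ vertices.

A cut {\bf splits} a set if both of its sides meet the set. A {\bf block} is a set of more than $2\kappa$ vertices which is not split by any member of $\cL$. A block meets exactly one side of each $B\in\cL$, and it is contained in the union of this side and $S(B)$. Since a block is larger than the union of two separators, we have:
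\begin{equation}\label{eq:meet}
\text{if a block meets a side $P$ and a side $P'$ of members of $\cL$, then $P\cap P'\neq\emptyset$.}
\end{equation}
A family $\cQ$ of blocks is {\bf complete} if, whenever two heads or two tails of members of $\cL$ (possibly equal) intersect, some block in $\cQ$ meets both of them.

\begin{lem}\label{split}
Let $B=(X,Y)$, $B_1$ and $B_2$ belong to $\cL$, and suppose that $B$ splits $Y_1\cap Y_2$. Then $Y\subseteq Y_1$, or $Y\subseteq Y_2$, or $X\subseteq (Y_1\cap Y_2)\cup S_1\cup S_2$.
\end{lem}

\begin{proof}
If $X$ meets neither $X_1$ nor $X_2$, the third alternative holds. If $X$ meets $X_j$, then $B$ and $B_j$ are dependent and hence comparable. Since $X$ meets $Y_j$, we cannot have $B_j\leq B$. Thus $Y\subseteq Y_j$.
\end{proof}

\begin{lem}\label{descent}
Every region meets a region that is a block.
\end{lem}

\begin{proof}
We use induction on the size of the region $Q$, and by symmetry assume that $Q=Y_1\cap Y_2$. If no member of $\cL$ splits $Q$, then $Q$ is itself a block. So let $B=(X,Y)\in\cL$ split $Q$ and apply Lemma \ref{split}.

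If $Y\subseteq Y_1$, then $Y\cap Y_2$ is a region properly contained in $Q$, and we are done by induction. The same applies if $Y\subseteq Y_2$.

Otherwise $X\subseteq Q\cup S_1\cup S_2$. By Lemma \ref{large} we have $|Q\cap Y|>2\kappa$, so
\[
|X|\leq|Q|-|Q\cap Y|+2\kappa<|Q|.
\]
By induction, $X$ meets a region $Q'$ that is a block. Then $Q'\subseteq X\cup S(B)\subseteq Q\cup S(B)\cup S_1\cup S_2$. Since $|Q'|>3\kappa$, it meets $Q$.
\end{proof}

Let $\cQ$ be a complete family of blocks. The {\bf trace} of $B\in\cL$ on $\cQ$ is the ordered partition of $\cQ$ into the {\bf tail part} and the {\bf head part}, consisting of the blocks that meet the tail and the head of $B$, respectively. Both parts are non-empty, by completeness. Two members of $\cL$ have disjoint heads, have disjoint tails, or are comparable. In each case a side of one is disjoint from a side of the other, so their traces are compatible by (\ref{eq:meet}).

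\begin{lem}\label{classes}
Let $\cQ$ be a complete family of blocks. Then $\cL$ can be partitioned into at most $4|\cQ|$ chains whose interiors are pairwise disjoint and are disjoint from every block in $\cQ$.

If $\cL$ is closed under reversal, then all these interiors are empty, and reversal matches the chains in pairs.
\end{lem}

\begin{proof}
Partition $\cL$ into classes of cuts with the same trace. By Lemma \ref{bipart} there are at most $4|\cQ|$ classes. By (\ref{eq:meet}), two cuts in one class are dependent, and hence comparable. So each class is a chain.

Let $B_1$ and $B_2$ be the smallest and largest members of a class, so that its interior is $X_1\cap Y_2$. A block in $\cQ$ either meets both $Y_1$ and $Y_2$, or meets both $X_1$ and $X_2$. In the first case it avoids $X_1$ and in the second it avoids $Y_2$. So it avoids the interior.

Let $B_3$ and $B_4$ be the smallest and largest members of a class as well, and suppose that $v\in X_1\cap Y_2\cap X_3\cap Y_4$. By completeness, some block meets both $Y_2$ and $Y_4$, and some block meets both $X_1$ and $X_3$. Thus the two traces have intersecting head parts and intersecting tail parts. By (\ref{eq:meet}), every member of one class is dependent on, and hence comparable with, every member of the other. Since $v\in X_1\cap Y_4$, we cannot have $B_4\leq B_1$, so $B_1\leq B_4$. Similarly $B_3\leq B_2$. Each of the two head parts is therefore contained in the other, and the two classes are the same.

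Suppose that $\cL$ is closed under reversal. Then $X_1$ is also a head of a member of $\cL$. If $X_1\cap Y_2\neq\emptyset$, some block in $\cQ$ meets both $X_1$ and $Y_2$, contradicting that $B_1$ and $B_2$ have the same trace. So the interior is empty. Reversing a cut exchanges the two parts of its trace, and so maps each class onto a different class.
\end{proof}

Let $Z,T\subseteq V$ with $Z\neq\emptyset$. We say that $T$ {\bf shields} $Z$ in a digraph on $V$ if at least one of the following holds:
\begin{itemize}
\item every arc entering $Z$ with its tail outside $T$ lies over an edge of $F$;
\item every arc leaving $Z$ with its head outside $T$ lies over an edge of $F$.
\end{itemize}

\begin{lem}\label{cores}
There is a complete family $\cQ$ of blocks together with pairwise disjoint non-empty sets $Q^\circ\subseteq Q$, for $Q\in\cQ$, with the following property. Each $Q^\circ$ is shielded in $H$ by a set $T$ such that $|T|\leq3\kappa$ and $|V\setminus(Q^\circ\cup T)|>2\kappa$.
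\end{lem}

\begin{proof}
Call two blocks equivalent if they meet the same side of every member of $\cL$. Among the regions that are blocks, choose one from each equivalence class. By Lemma \ref{descent} the resulting family $\cQ$ is complete.

Any two members of $\cQ$ are separated by a trace, and the traces remain compatible when restricted to a subfamily of $\cQ$. By repeated use of Lemma \ref{bipart}, we can list $\cQ$ as $Q_1,\dots,Q_N$ so that for each $j<N$ some $C_j\in\cL$ has a side which meets $Q_j$ and none of $Q_{j+1},\dots,Q_N$. Put $R_j=S(C_j)$ for $j<N$ and $R_N=\emptyset$, and let $Q_j^\circ=Q_j\setminus R_j$. These sets are non-empty. They are pairwise disjoint, since for $j<N$ the set $Q_j^\circ$ lies in the side of $C_j$ just mentioned.

By symmetry assume that $Q_j=Y_1\cap Y_2$ for cuts $B_1,B_2\in\cL$, and put $T=R_j\cup S_1\cup S_2$. An arc entering $Q_j^\circ$ with its tail outside $T$ belongs to $\delta(B_1)\cup\delta(B_2)$, so $T$ shields $Q_j^\circ$. The set $X_1$ is disjoint from $Q_j\cup S_1$ and has at least $4\kappa+2$ vertices by Lemma \ref{large}. Hence more than $2\kappa$ vertices lie outside $Q_j^\circ\cup T$.
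\end{proof}

\section{Proof of Theorem \ref{rank}}\label{sec:proof}

Assume that $\Phi<k$. Let $\cL_1$ be a maximal cross-free family of tight cuts of colour $1$. It is saturated.

In colour $2$, the reverse of a tight cut is tight and has the same edge set. Let $\cL_2$ be maximal among the cross-free families of tight cuts of colour $2$ that are closed under reversal. If a tight cut crosses no member of $\cL_2$, then neither does its reverse, and a cut never crosses its own reverse. So $\cL_2$ is saturated too.

For $i=1,2$, apply Lemma \ref{cores} to $\cL_i$ to obtain a family $\cQ_i$, and put $N_i=|\cQ_i|$ and $N=\max\{N_1,N_2\}$. Note that $N>0$ if there is a tight cut of either colour.

We have $|F|=\sum_{v\in V}d(v)/2$, and we regard $d(v)/2$ as the budget of the vertex $v$. The interiors of the chains of colour $1$ may use up the whole budget of their vertices. The rest of the rank will be paid for by sets of the following kind, chosen away from those interiors.

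\begin{lem}\label{thick}
Suppose that $T$ shields $Z$ in $D$, where $|T|\leq5\kappa$ and $Z\cup T\neq V$. Then $\sum_{v\in Z}d(v)\geq80k$.
\end{lem}

\begin{proof}
The digraph $D-(T\setminus Z)$ is $85k$-strong and has a vertex outside $Z$. So at least $85k$ of its arcs enter $Z$, and at least $85k$ leave $Z$. The arcs of one of these two kinds lie over distinct edges of $F$, each with an end in $Z$.
\end{proof}

\subsection{Cuts of colour $2$}

The next lemma links the two colours. It uses that they live on the same digraph, and that a cut of colour $2$ controls the arcs in both directions.

\begin{lem}\label{link}
Let $Q\in\cQ_2$. Then $Q^\circ$ contains a vertex $v$ with $d(v)\geq80k$, or it contains a block $Q'$ of $\cL_1$ with $\sum_{v\in Q'}d(v)\geq80k$.
\end{lem}

\begin{proof}
Put $Z=Q^\circ$ and let $T$ be given by Lemma \ref{cores}. Since $H_2$ is a complete biorientation, every edge between $Z$ and $V\setminus(Z\cup T)$ belongs to $F$. Assume that $d(v)<80k$ for all $v\in Z$.

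A {\bf piece of order $m$} is a non-empty set $Z\cap P_1\cap\dots\cap P_m$, where $P_1,\dots,P_m$ are all heads or all tails of members of $\cL_1$. The set $Z$ is the piece of order $0$. A piece of order $m$ is shielded in $D$ by the union of $T$ and the separators of the $m$ cuts. This union has at most $(3+m)\kappa$ vertices.

Let $Z'$ be a piece of order at most $3$, say one defined by heads, and let $v\in Z'$. Each of the at least $90k$ in-neighbours of $v$ lies in $Z'$, lies in the shielding set, or is joined to $v$ by an edge of $F$. Hence
\begin{equation}\label{eq:piece}
|Z'|\geq 90k-6\kappa-80k>2\kappa .
\end{equation}

Let $Q'$ be a smallest piece of order at most $2$. We claim that no cut $B=(X,Y)\in\cL_1$ splits $Q'$. Suppose that $B$ does. By symmetry we may assume that $Q'$ is defined by heads. If $Q'$ has order at most $1$, then $Q'\cap Y$ is a smaller piece of order at most $2$. So $Q'=Z\cap Y_1\cap Y_2$, and Lemma \ref{split} applies.

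If $Y\subseteq Y_1$, then $Z\cap Y\cap Y_2$ is a smaller piece of order $2$, and similarly if $Y\subseteq Y_2$. Otherwise $Z\cap X$ is a piece of order $1$ contained in $(Q'\setminus Y)\cup S_1\cup S_2$. The set $Q'\cap Y$ is a piece of order $3$, so (\ref{eq:piece}) gives
\[
|Z\cap X|\leq|Q'|-|Q'\cap Y|+2\kappa<|Q'|.
\]
Each case contradicts the choice of $Q'$, which proves the claim. By (\ref{eq:piece}), $Q'$ is a block of $\cL_1$.

The set $Q'$ is shielded by $T$ together with at most $2\kappa$ further vertices. Since $|V\setminus(Z\cup T)|>2\kappa$, some vertex lies outside both $Q'$ and this shielding set. Lemma \ref{thick} now gives the bound on the degree sum.
\end{proof}

\subsection{Stars}

\begin{lem}\label{stars}
If $v$ is the centre of a tight star, then $d(v)\geq85k$. The tight in-stars with centre $v$ and a given colour span a space of dimension at most $5\kappa+2$, and so do the tight out-stars.
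\end{lem}

\begin{proof}
Suppose that $v$ is the centre of a tight in-star of colour $i$. The set $T$ of any such star minimizes the value among all in-stars of colour $i$ with centre $v$. So $T$ consists of all in-neighbours $u$ of $v$ with $c_i(uv)>1$, together with some of those with $c_i(uv)=1$. Moreover,
\[
\sum_{u:\,uv\in A(D)}\min\{1,c_i(uv)\}=\Phi+\Gamma<5\kappa+2 .
\]
Hence at most $5\kappa+1$ arcs entering $v$ have weight at least $1$. All other arcs entering $v$ occur in each of these tight stars. It follows that $d(v)\geq 90k-5\kappa-1\geq85k$, and that the vectors of these stars are spanned by one fixed vector and at most $5\kappa+1$ coordinate vectors. Out-stars are symmetric.
\end{proof}

\subsection{The count}

Let $\cQ$ consist of the blocks in $\cQ_1$ together with one block $Q'$ for each $Q\in\cQ_2$ for which Lemma \ref{link} provides one. Then $\cQ$ is a complete family of blocks of $\cL_1$, and $|\cQ|\leq N_1+N_2$. Apply Lemma \ref{classes} to $\cL_1$ and $\cQ$, and let $I$ be the union of the interiors of the resulting chains. By Lemmas \ref{span} and \ref{chain}, the tight cuts of colour $1$ span a space of dimension at most
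\[
4(N_1+N_2)(2\kappa+1)+\sum_{v\in I}\min\{d(v)/2,2\}.
\]

Next apply Lemma \ref{classes} to $\cL_2$ and $\cQ_2$. The interiors are empty, and two chains matched by reversal have the same vectors. So the tight cuts of colour $2$ span a space of dimension at most $2N_2(2\kappa+1)$.

Define the cost $p(v)$ of a vertex $v$ as the sum of two terms:
\begin{itemize}
\item $\min\{d(v)/2,2\}$ if $v\in I$, and $0$ otherwise;
\item $4(5\kappa+2)$ if $v$ is the centre of a tight star, and $0$ otherwise.
\end{itemize}
The two bounds above and Lemma \ref{stars} give
\begin{equation}\label{eq:total}
\dim W_1+\dim W_2\leq 10N(2k-1)+\sum_{v\in V}p(v).
\end{equation}

Call $v$ {\bf free} if $v\notin I$ or $d(v)\geq8$. The centre of a tight star is free and satisfies $p(v)\leq20\kappa+10<d(v)/4$ by Lemma \ref{stars}. Every other free vertex satisfies $p(v)\leq d(v)/4$, and a vertex that is not free satisfies $p(v)\leq d(v)/2$. Therefore
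\begin{equation}\label{eq:cost}
\sum_{v\in V}p(v)\leq|F|-\frac14\sum_{v\text{ free}}d(v),
\end{equation}
and the inequality is strict if there is a tight star.

By Lemma \ref{classes}, every block in $\cQ$ is disjoint from $I$, and so consists of free vertices. The $N_1$ sets $Q^\circ$ with $Q\in\cQ_1$ are thus disjoint sets of free vertices, and each has degree sum at least $80k$ by Lemma \ref{thick}. By Lemma \ref{link}, each of the $N_2$ disjoint sets $Q^\circ$ with $Q\in\cQ_2$ also contains a set of free vertices with degree sum at least $80k$: either a block in $\cQ$ or a single vertex. Hence
\[
\sum_{v\text{ free}}d(v)\geq80kN .
\]
Combining this with (\ref{eq:total}) and (\ref{eq:cost}), we obtain
\[
\dim W_1+\dim W_2\leq |F|+10N(2k-1)-20kN=|F|-10N,
\]
with strict inequality if there is a tight star. At least one constraint is tight, so there is a tight star or $N>0$. In both cases $\dim W_1+\dim W_2<|F|$. This proves Theorem \ref{rank}, and with it Theorem \ref{main}. \hfill$\square$

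\section{Non-separating trees and other consequences}\label{sec:cons}

Corollary \ref{kriesell} follows from Theorem \ref{main} by taking a spanning tree of $(V,E_2)$. More generally, a $2t$-edge-connected graph has $t$ edge-disjoint spanning trees \cite{nashwilliams,tutte}, so we obtain the following.

\begin{coro}
If $D$ is $90\max\{k,2t\}$-strong, then $UG(D)$ has $t$ edge-disjoint spanning trees such that deleting all arcs lying over their edges leaves a $k$-strong digraph.
\end{coro}

A removable spanning tree allows the parities of all degrees to be prescribed.

\begin{coro}
Let $D$ be a $90k$-strong digraph and let $Z\subseteq V(D)$ have even size. Then $D$ has a $k$-strong spanning subdigraph in which the vertices with $d^+(v)+d^-(v)$ odd are exactly those of $Z$.
\end{coro}

\begin{proof}
Take $E_1,E_2$ as in Theorem \ref{main}, and let $Z'$ be the set of vertices of odd total degree in $D(E_1)$. The symmetric difference of $Z$ and $Z'$ has even size and $(V,E_2)$ is connected. So there is a set $J\subseteq E_2$ whose vertices of odd degree are exactly those of this symmetric difference. Add to $D(E_1)$ one arc over each edge of $J$.
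\end{proof}

The theorem also has a version for arc-connectivity.

\begin{coro}
The arc set of every $90k$-arc-strong digraph on at least two vertices can be partitioned into a $k$-arc-strong spanning subdigraph and a spanning subdigraph whose underlying multigraph is $k$-edge-connected. In particular, every $90$-arc-strong digraph has a non-separating spanning tree.
\end{coro}

\begin{proof}
Replace each vertex $v$ by a complete digraph $K_v$ on $90k+d^+(v)+d^-(v)$ vertices. Replace each arc $uv$ by an arc from $K_u$ to $K_v$, in such a way that no two of these arcs share a vertex. Deleting fewer than $90k$ vertices leaves a non-empty part of each $K_v$ and destroys fewer than $90k$ of the original arcs. So the new digraph is $90k$-strong. Apply Theorem \ref{main} to it and contract each $K_v$.
\end{proof}

\section{Remarks}\label{sec:remarks}

The natural strengthening of Theorem \ref{main} asks that both parts be directed.

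\begin{conj}\label{conj:both}
There is a constant $C$ such that every $Ck$-strong digraph has two arc-disjoint $k$-strong spanning subdigraphs.
\end{conj}

The case $k=1$ is equivalent to Conjecture \ref{conj:BY}, by the construction in the last proof. Our count does not reach Conjecture \ref{conj:both}. In Lemma \ref{chain}, an interior vertex with $d(v)\leq4$ may spend its whole budget, so we can afford long chains in only one colour. In the undirected colour the interiors are empty by Lemma \ref{classes}. With two directed colours, the same vertex could lie in the interior of a chain of each colour, and tight cuts of different colours cannot be uncrossed.

We have not tried to optimize the constant $90$, and it would be interesting to know how close to $2$ it can be taken. The proof selects a global maximum of a function that is not concave, and so it does not yield an efficient algorithm. We leave open whether a partition as in Theorem \ref{main} can be found in polynomial time.

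\end{document}
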